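\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[subsection]
\newtheorem{rem}[dfn]{Remark}
\newtheorem{exa}[dfn]{Example}
\theoremstyle{plain}
\newtheorem*{que}{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\dv}{div}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\renewcommand{\O}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\R}{\mathcal R}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\Sc}{\mathscr S}
\newcommand{\HH}{\mathbf H}
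\newcommand{\MM}{\mathbf M}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf Step #1:}}

\title[Kuga-Satake morphisms on compact moduli]{Kuga-Satake Morphisms on Compact Moduli of K3 Surfaces in Mixed Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Rizov extended the Kuga-Satake morphism for polarized K3 surfaces of degree $2d$ to almost all primes. We extend it to degenerate surfaces. At every prime $p$ not dividing the level, it extends to families of Kulikov surfaces. For odd $p$ we prove that the moduli stack of stable K3 pairs is proper and that the morphism extends to the resulting compactification. We then show that this compactification is semitoroidal outside a set of supersingular points, which is empty for $p>2d+3$. This carries a theorem of Alexeev and Engel from $\C$ to mixed characteristic.
\end{abstract}
\maketitle

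\section*{Introduction}

The Jacobian of a curve survives the degeneration of the curve: stable curves form a proper stack over $\Z$, and the Torelli morphism extends from it to the Satake compactification. In this note we establish the corresponding picture for K3 surfaces and their Kuga-Satake abelian varieties.

Fix a degree $2d$ and a level $n\ge3$. In characteristic zero the Kuga-Satake morphism is the period map to a Shimura variety $Sh$, followed by a finite morphism to a Siegel moduli space $\mathcal A$. Rizov \cite{Ri} extended it to the primes which do not divide $2dn$ or the degree of an auxiliary polarization, and which are not too ramified in its field of definition. After work of Maulik \cite{Mau}, Madapusi Pera \cite{MP1} extended the period map to all odd primes and proved that it is \'etale. For $p=2$ this is done on the smooth locus of the moduli space in \cite{KM,IIK}. All these results concern smooth surfaces.

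Over $\C$ one also understands the boundary. Let $R^{\rm rc}\in|L^m|$ be the sum of the rational curves in $|L|$ on a general polarized K3 surface $(X,L)$. The limits of the pairs $(X,R^{\rm rc})$ as stable pairs compactify the moduli space. Alexeev and Engel \cite{AE} proved that the normalization of this compactification is \emph{semitoroidal}: it lies between a toroidal compactification and the Baily-Borel compactification.

\begin{que}
At which primes does this compactification exist, does the Kuga-Satake morphism extend to it, and is it still semitoroidal?
\end{que}

Let $p\nmid n$. Write $\Sc$, $\Sc^\Sigma$ and $\Sc^*$ for the normal model of $Sh$ over $\Z_{(p)}$ and its toroidal and minimal compactifications. The last is finite over the Satake compactification $\mathcal A^*$. Let $\mathcal P$ be the stack over $\Z_{(p)}$ of stable limits of pairs $(X,R)$ with $R\in|L^m|$, and let $\overline F$ be the normalization in $Sh$ of the closure of the locus $R=R^{\rm rc}$ in its coarse space. Precise definitions are in Sections \ref{pairs} and \ref{char0}.

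\begin{thmA}
Let $p$ be an odd prime not dividing $n$. It may divide $d$.
\begin{enumerate}
\item The stack $\mathcal P$ and the space $\overline F$ are proper over $\Z_{(p)}$.
\item The Kuga-Satake morphism extends uniquely to $\overline F\to\Sc^*\to\mathcal A^*$.
\item There are a cone decomposition $\Sigma$ and a closed set $\Xi\subset\Sc_{\F_p}$ of supersingular points such that $\overline F\to\Sc^*$ is an isomorphism over $\Sc\setminus\Xi$, and its inverse extends to a morphism $\Sc^\Sigma\setminus\Xi\to\overline F$. If $p>2d+3$, then $\Xi=\emptyset$, so that $\overline F$ is semitoroidal.
\end{enumerate}
\end{thmA}

The set $\Xi$ cannot be dropped in general: for $p=3$ it is non-empty for every $d$ (Example \ref{three}). The proof rests on the following extension result, in which $p=2$ is allowed. Here $\K'$ is the normalized stack of polarized Kulikov families with level structure.

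\begin{thmB}
For every prime $p\nmid n$ the period map extends uniquely to a morphism $\K'\to\Sc^\Sigma$, whose image contains the boundary. In particular the Kuga-Satake abelian scheme extends to a semi-abelian scheme over $\K'$. It is abelian exactly where the surface is smooth.
\end{thmB}

For $p=2$ we obtain Theorem A only under the hypothesis that supersingular K3 surfaces in characteristic $2$ do not degenerate (Remark \ref{two}).

Several ideas come from earlier work. Log K3 surfaces are studied in \cite{Nk} and \cite{Ol}. Over $\C$, the families of Section \ref{families} go back to Gross, Hacking and Keel and to \cite{AE}, and the construction of stable limits to Shepherd-Barron, Laza, and Alexeev, Engel and Thompson. We follow \cite{AE} in deducing (3) from a rigidity property of rational curves, but need a proof of it that works for inseparable families. On the way we have to prove potential semistable and good reduction for all degrees; for $p>2d+4$ see \cite{Mau,Mat,LM}. The use of Hecke operators and twisted sheaves for good reduction is due to Bragg and Yang \cite{BY}, who reduce the case $p\nmid2d$ to the Hecke orbit conjecture, since studied by D'Addezio and van Hoften. For smooth surfaces, Theorem B is close to a mapping property of integral canonical models due to Madapusi and Youcis.

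\medskip\noindent{\bf Notations and conventions}

\smallskip\noindent
We work over $\Z_{(p)}$. A \emph{trait} is the spectrum of a complete discrete valuation ring $\O_K$ with algebraically closed residue field, and we freely replace $K$ by finite extensions. The \emph{graph} of a rational map is the closure of its graph. Each point of it is the centre of a trait with generic point in any given dense open set. If the source is normal and the target proper, then the fibres of the graph over the source are connected, and the map is regular wherever they are finite (Zariski's Main Theorem).

\section{Degenerate K3 surfaces}

\subsection{Kulikov families}
A \emph{Kulikov surface} over an algebraically closed field $k$ is a proper surface $X=\bigcup_{i\in I}V_i$ with simple normal crossings, whose double locus $D_i\subset V_i$ is anticanonical, and which has one of three types.
\begin{itemize}
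\item[I.] It is a smooth K3 surface.
\item[II.] The $V_i$ form a chain and the double curves are copies of an elliptic curve $E$. The ends are rational. The other $V_i$ are ruled over $E$, possibly with reducible fibres, and their two double curves are sections.
\item[III.] The $V_i$ are rational, the $D_i$ are cycles of rational curves, and the dual complex is a $2$-sphere.
\end{itemize}
In all cases $\omega_X\cong\O_X$ and $H^1(X,\O_X)=0$. The \emph{strata} are the components, double curves and triple points. Let $\Pi\subset\bigoplus{\rm NS}(V_i)$ be the lattice of classes whose degrees agree on the two sides of each double curve. It contains the classes $\xi_i$, equal to $-D_i$ on $V_i$ and to $V_i\cap V_j$ on $V_j$ for $j\neq i$. These are orthogonal to all of $\Pi$.

In type III, represent $\mu\in\Pi$ by line bundles on the $V_i$ and choose isomorphisms along the double curves. Their failure to be compatible at the triple points is a class $\chi_\mu\in H^2(S^2,k^\times)=k^\times$. It is trivial exactly when $\mu$ comes from $\Pic X$.

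\begin{dfn}
A \emph{Kulikov family} over $S$ consists of a proper flat algebraic space $X\to S$, a function $t$ on $S$, line bundles with sections $(\N_i,s_i)_{i\in I}$, and a trivialization of $\bigotimes\N_i$ taking $\prod s_i$ to $t$. We require the fibres over $t\ne0$ to have type I, and those over $t=0$ to have type II or III with $V_i=\{s_i=0\}$. At a point on exactly $r$ of the $V_i$, suitable local equations of the $s_i$ must define a smooth morphism to $\{x_1\cdots x_r=t\}$.

A \emph{polarization} is a line bundle $L$ with $L^2=2d$, together with integers $b>0$ and $a_i$, such that $H=L^b\otimes\bigotimes\N_i^{a_i}$ has the following property.
\begin{itemize}
\item[(P)] On each component of each geometric fibre, $H$ is nef and big, and has degree zero only on $(-2)$-curves disjoint from the double locus.
\end{itemize}
We denote the stack of polarized Kulikov families by $\K$.
\end{dfn}

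The $(\N_i,s_i)$ and $t$ define log structures for which $X\to S$ is log smooth.

\begin{lem}\label{def}
Log deformations of a fibre of type II or III are unobstructed. The stack $\K$ is algebraic and locally of finite type, and $t\colon\K_\Q\to\mathbb A^1$ is smooth.
\end{lem}
\begin{proof}
By duality, the first claim follows if every $\eta\in H^0(X,\Omega^1_{\log})$ vanishes (compare \cite{Nk}). The residues of the $\eta|_{V_i}$ along double curves are constants, opposite on the two sides.

In type II the residue theorem on the rulings shows that they agree up to sign. If they are non-zero, no $V_i$ contains a $(-1)$-curve, since it would meet $D_i$ once. Then $\sum D_i^2=\sum K_{V_i}^2\ge16$, whereas the existence of the $\N_i$ gives $\sum D_i^2=0$. So $\eta$ is regular on each $V_i$. It vanishes on a rational end, and then successively along the chain.

In type III the residues form a $1$-cocycle on the sphere, so they are differences $c_i-c_j$. The residue sequence gives $\sum c_i\xi_i=0$ in $\bigoplus\Pic(V_j)\otimes k$, and we must show that all solutions $(c_i)$ are constant. In characteristic zero, take a rational solution and restrict to a $V_j$ with $c_j$ maximal. In characteristic $p$ we may suppose that the $c_i$ are integers with $|c_i-c_j|<p$ and $\sum c_i\xi_i=p\mu$. Then $\chi_\mu^p=1$, so $\mu$ is a line bundle. Its Euler characteristic is $2+\mu^2/2=2$. After changing signs it therefore has a section $s\ne0$. Let $J$ be the set of $i$ with $s|_{V_i}\neq0$, and take $j\in J$ with $c_j$ maximal. Then
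\[
\sum_{i\in J\setminus\{j\}}\frac{c_i-c_j}{p}\,(V_i\cap V_j)+\sum_{i\notin J}\Bigl(\frac{c_i-c_j}{p}-1\Bigr)(V_i\cap V_j)
\]
is an effective class on $V_j$. Hence every neighbour $i$ of $j$ lies in $J$ and has $c_i=c_j$. By connectedness $(c_i)$ is constant.

By (P), the powers of $H$ contract the $(-2)$-curves of degree zero to rational double points. This gives a flat projective family, compatibly with base change. Simultaneous resolutions of such a family are represented by an algebraic space \cite{Ar}. The remaining data are representable and the conditions are open, so $\K$ is algebraic. In characteristic zero $c_1(L)\in H^1(\Omega^1_{\log})$ has square $2d\ne0$. Cup product with it therefore maps $H^1(T_{\log})$ onto $H^2(\O)$, and $(X,L)$ is unobstructed.
\end{proof}

\subsection{Spreading out a Kulikov surface}\label{families}
Let $X_0$ be a complex point of $\K$ with $t=0$. In type III let $\G=\G_m$ over $Y=\Spec\Z_{(p)}$. In type II let $\G$ be the universal elliptic curve over the modular curve $Y$ of level $n$.

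\begin{prp}\label{spread}
There is a family of Kulikov surfaces over some $T=\G^N$, with constant groups ${\rm NS}(V_i)$ and with $X_0$ as a fibre, such that:
\begin{enumerate}
\item the class $H\in\Pi$ satisfies {\rm(P)} on every fibre;
\item there are morphisms $\chi_\mu\colon T\to\G$, additive in $\mu\in\Pi$, such that $\mu$ comes from a line bundle locally on a $T$-scheme exactly when $\chi_\mu$ is trivial there;
\item for $\mu\neq0$, the morphism $\chi_\mu$ is a non-trivial homomorphism, up to a factor $\pm1$ in type III.
\end{enumerate}
\end{prp}
\begin{proof}
\step1 We decompose $H$ on a component $(V,D)$, in the manner of Harbourne and of Engel and Friedman. Let $c_0$ be the minimum of $H\cdot C/D\cdot C$ over the $K_V$-negative extremal rational curves. It exists because $1\le D\cdot C\le3$, and $c_0>0$ by (P). By the cone theorem $H-c_0D$ is nef. Contract a ray attaining the minimum. If it is a $(-1)$-curve, repeat with the nef class to which $H-c_0D$ descends. We obtain blow-downs $\pi_a\colon V\to V^{(a)}$, ending with $\PP^2$ or with a $\PP^1$-bundle, and
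\begin{equation}\label{dec}
H\equiv c_0D+\sum_{a>0}c_a\pi_a^*(\pi_{a*}D)+cf,\qquad c_a,c\ge0,
\end{equation}
where $f$ is the fibre class and $c=0$ for $\PP^2$.

Consider a deformation of this tower of anticanonical pairs in which $f$ stays nef. The degrees of $H$ on the components of $D$ do not change. For any other curve $C$, \eqref{dec} gives $H\cdot C\ge c_0D\cdot C\geq 0$. If $H\cdot C=0$, then $C$ is disjoint from $D$, and it is a $(-2)$-curve by the Hodge index theorem. So (P) persists.

\step2 Type III. After blowing up nodes of the boundary, any pair $(V,D)$ is obtained from a toric pair by blowing up smooth points of the boundary \cite[Proposition 1.3]{GHK}. We apply this to the last pair of the tower, with one precaution. If that pair is ruled and its boundary contains no fibre, we first make an elementary transformation at a node. Then $f$ is the class of a boundary component, so it stays nef under deformation.

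Thus the tower arises from a toric pair by blowing up nodes, contracting boundary $(-1)$-curves, and blowing up smooth boundary points. Perform the same operations over $\Z$, with a new coordinate in $\G_m$ for each point of the last kind. Glue the resulting families, with one more coordinate in $\G_m$ for each double curve. The obstruction $\chi_\mu$ is a unit on a split torus over $\Z$, so it is a character up to sign.

Suppose that $\chi_\mu$ is constant. The exponent of a gluing coordinate in it is, up to sign, the degree of $\mu$ on that double curve. So these degrees vanish. Then $\chi_\mu$ is the product of the classes $\mu|_{D_i}\in\Pic^0(D_i)=\G_m$. They depend on disjoint sets of coordinates, so each is constant. Now undo the operations one at a time. Those at nodes do not change $D^\perp$. The coordinate of a blown-up smooth point has exponent $\pm\mu\cdot e$, where $e$ is its exceptional curve, so $\mu$ descends. On a toric pair $D^\perp=0$. Hence $\mu=0$.

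\step3 Type II. The last surface of a tower is one of
\[
\PP H^0(E,M_1),\qquad \PP(u_*M_2),\qquad \PP(\O_E\oplus M_3).
\]
Here the $M_a$ are line bundles on $E$, $\deg M_1=3$, and $u\colon E\to\PP^1$ is given by a line bundle $M_0$ of degree $2$. These constructions make sense over any base. Identify each $\Pic^e(E)$ with $E$. Take a coordinate in $\G$ for each $M_a$ and each blown-up point, and glue by the identity of $E$.

Let $\chi_\mu\in\Pic^0(E)$ be the sum, over the double curves, of the restriction of $\mu$ from the left minus its restriction from the right. Line bundles on the middle components can be twisted by $\Pic^0(E)$, so this is well defined and is the only obstruction. The contributions of the $V_i$ involve disjoint sets of coordinates. That of an end vanishes only if $\mu|_{V_i}=0$, and that of a middle component only if $\mu|_{V_i}\in\Z f$. As the degrees match, $\chi_\mu=0$ forces $\mu=0$.
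\end{proof}

Let $T^+\subset T$ be cut out by the $\chi_{\xi_i}$, and $T^L\subset T^+$ by $\chi_L$. Since $L^2>0$, the class $L$ is independent of the $\xi_i$. By (3), both schemes are flat local complete intersections over $Y$, and $T^L$ is a Cartier divisor in $T^+$.

Locally on $T^+$ the $\xi_i$ give line bundles $\N_i$ with trivial product. The equations of $V_i\cap V_j$ in the $V_j$ glue, after scaling, to sections $s_i$, because the dual complex minus a vertex has no $H^1$. The log structures so obtained correspond to trivializations of $\mathcal Ext^1(\Omega^1_X,\O_X)$ on the double locus. They form a torsor $B^+\to T^+$ under a split torus, trivial in type III. Let $B$ be its restriction to $T^L$. We get a morphism $B\to\K$ with $t=0$ whose image contains $X_0$.

\subsection{Stable pairs}\label{pairs}
A \emph{stable pair} $(X,R)$ is a connected reduced projective Gorenstein surface with $\omega_X\cong\O_X$ and $H^1(\O_X)=0$, together with an ample effective Cartier divisor, such that $(X^\nu,D^\nu+\epsilon R)$ is log canonical for small $\epsilon>0$. Here $D^\nu$ is the conductor on the normalization.

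\begin{lem}
Let $(\X,\R)$ be a flat projective family over a trait whose special fibre $(X_0,R_0)$ is stable. Then $(\X^\nu,\Delta)$ is log canonical, where $\Delta=\mathcal D^\nu+X_0+\epsilon\R$.
\end{lem}
\begin{proof}
Inversion of adjunction for surfaces shows that $\mathcal D^\nu$ is reduced. Threefold pairs have dlt modifications in all residue characteristics (\cite{Ko1}, with \cite{TY}). That is, there is a proper birational $g\colon\mathcal Y\to\X^\nu$ such that $\Delta'=g^{-1}_*\Delta+{\rm Exc}(g)$ is dlt and $K_{\mathcal Y}+\Delta'$ is $g$-nef. Write $g^*(K+\Delta)=K_{\mathcal Y}+\Delta'+G$. By the negativity lemma $G\ge0$, and its support is a union of fibres of $g$. If $G\ne0$, it meets the strict transform of $X_0$ in a curve. Along that curve the different has coefficient greater than $1$, contradicting stability.
\end{proof}

Applied after all finite base changes, the lemma shows that the constructible condition of stability passes to generizations. So it is open, and stable pairs form an algebraic stack. Let $\mathcal P$ be the closure in it of the locus of smooth pairs in characteristic zero with $R\in|L^m|$ and $L$ primitive of degree $2d$. By the lemma, two stable extensions of such a pair over a trait are log canonical models of each other, so they coincide; the argument of \cite[Theorem 11.40]{Ko2} is independent of the characteristic. Thus the diagonal of $\mathcal P$ is proper. It is also affine, hence finite. Let $P$ be the coarse space.

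\begin{prp}\label{limit}
Let $\X$ be a polarized Kulikov family over a trait, with smooth generic fibre of characteristic zero, and let $R\in|L_K^m|$ be ample. Then $(X_K,R)$ has a stable limit after a finite extension. On the limit, $8R$ is very ample and has no higher cohomology. The limit determines the type of $X_0$.
\end{prp}
\begin{proof}
\step1 We arrange that the closure $\R$ of $R$ contains no stratum. At the generic point of each minimal stratum, expand a local equation of $R$ as a series of monomials in the $x_i$ and a uniformizer, with unit coefficients. The minimum of the valuations of these monomials is a rational piecewise affine function on the corresponding simplex. After extending $K$, choose a unimodular subdivision of the dual complex on whose cells all these functions are affine.

The corresponding toric modification is a regular model with trivial canonical bundle. Its special fibre $X_0'$ is a Kulikov surface of the same type. At each of its minimal strata the equation is a monomial times a unit. So $R_0=\R|_{X_0'}$ contains no stratum.

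\step2 We make $\R$ nef. A curve $C\subset V_i$ with $\R\cdot C<0$ lies in $R_0$, so it is not a double curve, and $C^2<0$. By adjunction it is smooth and rational, with $(C^2,C\cdot D_i)=(-1,1)$ or $(-2,0)$.

In the first case its normal bundle is $\O(-1)^2$. The Atiyah flop contracts it in $V_i$ and blows up the adjacent component. In the second case use the flop of \cite[Proposition 4.2]{LM}, whose construction is local along $C$. It keeps the special fibre and replaces $R_0$ by $R_0+(\R\cdot C)C$. In both cases $\R$ still contains no stratum.

The blow-ups of $C$ and of the flopped curve define the same valuation, the only one of discrepancy $1$ with centre in $C$. By the negativity lemma the multiplicity of $\R$ along it drops. So the sum of the multiplicities of $\R$ along the curves of the special fibre drops, and the process ends.

\step3 Now let $X$ be the special fibre and $R$ the divisor on it. This divisor is nef and connected, $R^2>0$, and $\omega_R=\O_R(R)$. Write $R_i=R|_{V_i}$. A subcurve $C\subset R$ is a union of divisors $C_i\le R_i$. Adjunction on the $V_i$ gives
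\[
R\cdot C-(2p_a(C)-2)=\sum_iC_i\cdot(R_i-C_i)+\sum_x\bigl|(C_i\cdot D_i)_x-(C_j\cdot D_j)_x\bigr|,
\]
where $x$ runs over the points of $R$ on double curves $V_i\cap V_j$.

If $R_i^2>0$, the $i$-th term is positive unless $C_i$ is $0$ or $R_i$, because nef and big divisors are numerically connected. If $R_i^2=0$, Zariski's lemma shows that it is positive unless $C_i$ is proportional to $R_i$ on each connected component of $R_i$. In these exceptional cases the term is zero. Since $R$ is connected and some $R_i$ is big, the right side is positive for $0\ne C\ne R$.

By duality on subcurves \cite[Theorem 1.1 and \S2]{CFHR} it follows that $h^0(\O_R)=1$. It also follows that $\omega_R^a$ is globally generated with vanishing $H^1$ for $a\ge2$, since $aR\cdot C\ge2p_a(C)$ for every $C$. The first fact gives $H^1(X,R)=H^1(X,-R)^\vee=0$. By induction $H^{>0}(X,aR)=0$ for $a\ge1$, and $|aR|$ is free for $a\ge2$.

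\step4 We obtain a birational morphism $g\colon\X\to\overline\X={\rm Proj}\bigoplus H^0(a\R)$, compatible with base change, with $Rg_*\O=\O$. The divisor $\R$ descends to an ample Cartier divisor. By duality $\overline\X$ is Gorenstein with trivial canonical bundle. The pair $(\X,X+\epsilon\R)$ is log canonical and $g$ is crepant, so the special fibre of $\overline\X$ is stable. Castelnuovo-Mumford regularity with respect to $2R$ shows that $8R$ is very ample on it.

Each component of its normalization is crepant birational to some $(V_i,D_i)$. It has no log canonical places in type I, elliptic ones in type II, and rational ones in type III.
\end{proof}

\begin{rem}\label{depends}
The proof shows that the stable limit depends only on the pair $(X_0',R_0)$ of Step 1.
\end{rem}

\subsection{Rational curves}
Let $X$ have type II or III over $k$, and let $u\colon C\to X$ be a stable map of genus zero whose image contains no stratum. A connected component $\gamma$ of $u^{-1}({\rm Sing}\,X)$ maps to a point of a double curve. Call $u$ \emph{balanced} if, for every $\gamma$, the branches leaving $\gamma$ on the two sides have the same total contact order with the double curve.

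\begin{lem}\label{rigid}
Only countably many curves in $X$ are images of balanced maps.
\end{lem}
\begin{proof}
Balanced maps form a countable union of constructible families. So it suffices to show that the image of a balanced map over a function field $\kappa$ in one variable over $k$ is constant. Enlarge $\kappa$ so that all components and special points are rational.

First we show that the points $u(\gamma)$ are constant. Let $\G$ be $E$ or $\G_m$ according to the type. A $\kappa$-point $x$ in the smooth locus of $D_i$ has a class $[x]_i$ in the torsion-free group $\G(\kappa)/\G(k)$, which vanishes exactly when $x$ is constant. Orienting the dual complex, we choose signs so that $[x]_j=-[x]_i$ on $V_i\cap V_j$.

Consider the tree whose vertices are the $\gamma$ and the components of $C$ outside them. Give an edge from a component in $V_i$ to $\gamma$ the flow $w[u(\gamma)]_i$, where $w$ is the contact order. Give the other edges flow zero. The flows sum to zero at every vertex:
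\begin{itemize}
\item at $\gamma$, because $u$ is balanced;
\item at a component in a rational $V_i$, because $\Pic V_i$ is discrete;
\item at a component in an elliptic ruled $V_i$, because it covers a smooth fibre or lies in one of the constant singular fibres.
\end{itemize}
Such a flow on a tree is zero. This proves the claim, and with it the lemma for curves in elliptic ruled components.

Let $V=V_i$ be rational, and suppose that a component $\PP^1_\kappa\to V$ moves. Then $\kappa(\PP^1)$ is a finite extension of $k(V)$. Choose a prime $\ell\ne p$ not dividing its degree. By the Artin-Mumford sequence \cite{AM} there is a non-zero $\alpha\in\Br(V\setminus D_i)[\ell]$. Its residue is a non-trivial \'etale cover of $E$ in type II. In type III it consists of the covers of the components of $D_i$ given by $\ell$-th roots of oriented coordinates. These covers split at the constant points $u(\gamma)$. So the pull-back of $\alpha$ is unramified, and lies in $\Br(\PP^1_\kappa)=\Br(\kappa)=0$. Corestriction gives $\alpha=0$, a contradiction.
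\end{proof}

\section{Kuga-Satake morphisms and Shimura varieties}

\subsection{Characteristic zero}\label{char0}
Let $\Lambda_d=E_8^2\oplus U^2\oplus\langle2d\rangle$, of signature $(19,2)$. Let $Sh$ be the Shimura variety over $\Q$ of ${\rm CSpin}(\Lambda_d)$ with spin level $n$, as in \cite{Ri}. It carries the Kuga-Satake abelian scheme $A$. Let $\mathcal F$ be the stack over $\Q$ of K3 surfaces with a primitive nef class of degree $2d$.

By \cite{Ri} and \cite[\S5]{MP1} there are a finite \'etale cover $\mathcal F'\to\mathcal F$ and an \'etale surjective period map $\mathcal F'\to Sh$. For every $\ell$ it identifies the local system $\Lambda_d\otimes\Z_\ell$ with primitive cohomology. Let $\K^\circ\subset\K$ be the open substack where $pt\ne0$ and $L$ is primitive. We define $\K'$ to be the normalization of its closure in $\K^\circ\times_{\mathcal F}\mathcal F'$. By Lemma \ref{def} and Abhyankar's lemma, $\K'_\Q\to\K_\Q$ is \'etale locally given by roots of $t$.

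We use the theorem of Alexeev and Engel \cite{AE} in the following form. The rule $(X,L)\mapsto(X,R^{\rm rc})$ defines a quasi-finite morphism $\rho\colon Sh\to P$, and $\rho$ extends to every sufficiently fine toroidal compactification of $Sh$. We let $\overline F\supset Sh$ be the normalization in $Sh$ of the closure of $\rho(Sh)$ in $P$.

\subsection{Integral models}\label{models}
As in \cite{IIK}, embed $\Lambda_d$ in the lattice $\widetilde\Lambda$ obtained by replacing $\langle2d\rangle$ with the quadratic form $dx^2+xy+py^2$. Over $\Z_p$ this form is a hyperbolic plane, and the embedding becomes that of $\Lambda_d$ in the K3 lattice. The Shimura variety of $\widetilde\Lambda$ has a smooth canonical model \cite{KM}. By Zarhin's trick this model is finite over a moduli scheme $\mathcal A$ of principally polarized abelian varieties with level $n$. Over $Sh$ the universal abelian scheme is isogenous to a power of $A$ and has $A$ as a direct factor.

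Let $\Sc$, $\Sc^\Sigma$, $\Sc^*$ be the normalizations in $Sh$ of $\mathcal A$, of a smooth projective toroidal compactification $\mathcal A^\Sigma$, and of $\mathcal A^*$. We need the following facts from \cite[IV, V]{FC} and \cite[Theorems 1 and 3]{MP2}.
\begin{itemize}
\item[(a)] $A$ extends to a semi-abelian scheme over $\Sc^\Sigma$. The boundary strata are flat over $\Z_{(p)}$ and have the usual description by twisted torus embeddings.
\item[(b)] The boundary of $\Sc^*$ consists of cusps finite over $\Z_{(p)}$ (type III) and of curves finite over the affine $j$-line (type II).
\item[(c)] Call a component $\ZZ$ of the stratum of a one-dimensional cone a \emph{ray stratum}. It has dimension $19$. In type III it is a $\G_m^{18}$-torsor over a finite $\Z_{(p)}$-scheme. In type II it is projective over the $j$-line, and its complex fibres are unions of abelian varieties.
\item[(d)] There is a Cartier divisor $\mathcal D$, locally defined by a monomial in the boundary coordinates, such that $-\mathcal D$ is ample over $\Sc^*$.
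\end{itemize}
A trait with generic point in $\Sc$ and centre on the boundary determines a ray. After refining $\Sigma$, its centre lies on a ray stratum.

\subsection{Hasse invariants}
Over $\Sc_{\F_p}$ there is a self-dual $F$-crystal $(\HH,\varphi)$ of rank $22$ attached to $\widetilde\Lambda$, with Hodge numbers $(1,20,1)$ in degrees $-1,0,1$; see \cite[\S4]{AGHM} and \cite[\S4]{IIK}. We evaluate it on Witt vectors of perfections. Put $\MM=\HH\cap\varphi^{-1}\HH$. Then $\HH/\MM=\omega^{-1}$, where the Hodge bundle $\omega$ is ample.

\begin{lem}\label{crys}
Suppose that the K3 surface of $x\in Sh(K)$ has a smooth proper model over a trait of mixed characteristic, with special fibre $X_0$. Then $x$ specializes to a point $x_0\in\Sc$, and $\HH_{x_0}\cong H^2_{\rm cris}(X_0)(1)$.
\end{lem}
\begin{proof}
Inertia acts trivially on $\Lambda_d\otimes\Z_\ell$, so $A_x$ has potentially good reduction. The Galois lattices $\widetilde\Lambda\otimes\Z_p$ and $H^2(X_{\overline K},\Z_p(1))$ are isomorphic, being glued in the same way from primitive cohomology and a trivial line. The Breuil-Kisin functor recovers $\HH_{x_0}$ from the first \cite[\S4]{IIK}. It recovers crystalline cohomology, which is torsion-free, from the second \cite[Theorem 14.6]{BMS}.
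\end{proof}

The next lemma is a version of the Hasse invariants of Ogus and of van der Geer and Katsura. For $h\geq1$ let $N_h\subset\Sc_{\overline\F_p}$ be the locus where $p\varphi^i\HH\subset\MM$ for $0\le i<h$. Thus $N_1$ is the whole fibre.

\begin{lem}\label{hasse}
The set $N_{h+1}$ is the zero set in $N_h$ of a section of a positive power of $\omega$, and $N_{12}$ is the supersingular locus. A proper subvariety is a point if it lies in some $N_h\setminus N_{h+1}$, or if the crystals at its closed points are all isomorphic.
\end{lem}
\begin{proof}
On $N_h$ the operator $p\varphi^h$ preserves $\HH$ and $\MM$. It induces a section of $\omega^{p^h-1}$ on the perfection, with zero set $N_{h+1}$. Where the section is non-zero, $\varphi$ has the slope $-1/h$, and by duality also $1/h$. Then $2h\le22$. So on $N_{12}$ all $\varphi^i\HH$ lie in $p^{-1}\HH$, and all slopes are zero. As $\omega$ is ample, only the case of a constant supersingular crystal remains.

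Put $\HH_i=\HH+\dots+\varphi^i\HH$, and let $\sigma\geq1$ be the first index for which this is $\varphi$-stable. The $\HH_i/\HH$ have constant rank, so they are subbundles of $p^{-1}\HH/\HH$. The map $\varphi^\sigma$ identifies $\HH_\sigma/\HH_{\sigma-1}$ with $\omega^{-p^\sigma}$. Since $\varphi$ preserves volumes, $\varphi^{-1}\HH$ lies in $\HH_\sigma$ and not in $\HH_{\sigma-1}$. So the same quotient is $\varphi^{-1}\HH/\MM\cong\omega$. Thus $\omega$ is torsion on the subvariety.
\end{proof}

\section{Extension of the Kuga-Satake morphisms}

\subsection{The extension result}
In this section and the next, $p$ is arbitrary.

\begin{thm}\label{ext}
The period map extends uniquely to $\K'\to\Sc^\Sigma$. Surfaces of type I map to $\Sc$, and surfaces of type II or III map to boundary strata of the same type. The stratum is locally constant along $t=0$.
\end{thm}
\begin{proof}
Let $S$ be a smooth chart of $\K'$, let $s$ be a geometric point of $S$, and let $F$ be the fibre over $s$ of the normalized graph. We show that $F$ is finite.

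\step1 Take a trait centred at a point of $F$, with $pt\ne0$ at its generic point. Subdivide the pulled-back family to make it semistable. The weight spectral sequence (see \cite{Mat} for algebraic spaces) computes the monodromy $N$ on $\ell$-adic $H^2$. In type I it is zero. In type II we have $N^2=0$, and $N$ induces multiplication by the number of double curves on $H^1(E)$. In type III, $N^2$ induces multiplication by the number of triple points. Hence $F$ lies over the part of $\Sc^*$ having the type of $X_s$.

\step2 Suppose that $X_s$ has type I. We may take $s$ over a closed point of characteristic $p$. The crystal is constant on $F$ by Lemma \ref{crys}, so $F$ is finite by Lemma \ref{hasse}.

\step3 Suppose that $t(s)=0$. By (b), the proper connected scheme $F$ maps to a point of $\Sc^*$. By (d), it suffices to show that $\mathcal D$ is torsion on $F$.

The higher direct images of $\Z/\ell^a$ under a proper, log smooth and exact morphism are locally constant for the Kummer \'etale topology \cite[Theorem 13.1]{Na}. As in the classical case, this combines proper base change with a local acyclicity which is \'etale local on the source, so it applies to algebraic spaces. Thus, over the strict localization at $s$, the $\ell$-adic monodromy of the K3 surface becomes finite after adjoining the $\ell$-power roots of $t$. The same holds for $A$, since ${\rm Spin}\to{\rm SO}$ has finite kernel.

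Let $\Omega$ be the fraction field of the complete strictly local ring of the normalized graph at $y\in F$, and let $q$ be a boundary monomial. By Mumford's construction \cite[III.7]{FC}, the field $\Omega(A[\ell^\infty])$ contains all $\ell$-power roots of a power of $q$. By Kummer theory, $q$ is therefore a $\Q_\ell$-multiple of $t$ in $(\varprojlim\Omega^\times/\ell^a)\otimes\Q$. Taking valuations gives
\[
\dv(q)=c\,\dv(t)\quad\text{near }y,\qquad c\in\Q.
\]
Apply this to a local equation of $\mathcal D$. As $t$ vanishes on $F$, the number $c$ is unique and locally constant on $F$, hence constant. So $\mathcal D$ is torsion on $F$.

Finally, the displayed relation shows that the same monomials vanish at all points of $t=0$ near $s$. This is the last assertion.
\end{proof}

\begin{rem}
Take $t=1$. For a family of polarized K3 surfaces over any normal base flat over $\Z[1/n]$, with a lift of its generic fibre to $\mathcal F'$, the abelian scheme $A$ extends. In particular the conditions on $p$ in \cite{Ri} reduce to $p\nmid n$.
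\end{rem}

\subsection{The boundary}

\begin{lem}\label{onto}
Let $B$ be as in Section \ref{families}. Let $C$ be an irreducible component of $B\times_\K\K'$ which meets characteristic zero. If the image of $\phi\colon C\to\Sc^\Sigma$ meets a ray stratum $\ZZ$, then $\phi(C)=\ZZ$, and the fibres of $\phi$ have dimension at most $\dim B-19$.
\end{lem}
\begin{proof}
By Theorem \ref{ext} we have $\phi(C)\subset\ZZ$. With its reduced structure, $C$ is finite over $B$, and \'etale over it in characteristic zero.

\step1 The map $\phi$ is dominant. By Lemma \ref{def}, a complex point of $C$ is the centre of a Kulikov degeneration. Its image in $\ZZ$ determines the nilpotent orbit, and hence the mixed Hodge structure on $\ker N$. This is $H^2(X_0,\Q)$ modulo the $\xi_i$. Its extension class is $\chi\in{\rm Hom}(\Pi/\langle\xi_i\rangle,\G)$, and in type II its weight one part is $H^1(E)$. The rank of $\Pi/\langle\xi_i\rangle$ is $19$ in type III and $18$ in type II. For these facts see \cite{FS} and \cite[\S4]{AE}.

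So $\chi$, together with $E$ in type II, takes countably many values on each complex fibre of $\phi$. By Proposition \ref{spread}(3) these data vary in $18$ dimensions on each component of $B_\C$. This proves the claim.

\step2 Type III. The components of $B_{\overline\Q}$ are torsion translates of subtori, and connected finite \'etale covers of tori are tori. So there is a finite surjection $\G^r_{m,\O}\to C$, where $\O$ is the integral closure of $\Z_{(p)}$ in a number field. By (c), the induced map to $\ZZ$ is given by $18$ units, that is, by monomials with coefficients in $\O^\times$. Their exponents are independent by Step 1. Such a map is surjective with equidimensional fibres in every characteristic.

\step3 Type II. The complex fibres of $C\to T^L$ are unions of tori. By Step 1 and (c) each torus maps to an abelian variety, so $\phi$ contracts it. The connected components of these fibres form a finite \'etale cover of $T^L_\Q$. A connected finite \'etale cover of an abelian variety is dominated by multiplication by an integer. Hence there are a finite normal cover $Y'\to Y$, a finite morphism $T'=\G^r_{Y'}\to T^L$, and a component $C'$ of $C\times_{T^L}T'$ surjecting onto $C$, on which $\phi$ factors through a rational map $\phi'\colon T'\dashrightarrow\ZZ$. This map is regular, because $T'$ is normal and $C'\to T'$ locally has finite multisections.

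By Step 1 the two $j$-invariants on $T'$ satisfy a modular equation, so each is integral over the other. Therefore $\phi'$ is proper, hence surjective, and each of its fibres lies in finitely many of the abelian varieties $T'_y$. The non-empty fibres of a morphism from an abelian variety to a projective scheme all have the dimension of the kernel of the homomorphism $T'_y\to(T'_y)^t$ defined by the pull-back of an ample bundle. This dimension is independent of $y$. So $\phi'$ is equidimensional, and the lemma follows.
\end{proof}

\begin{prp}\label{local}
Every ray stratum $\ZZ$ is in the image of $\K'$. Let $z\in\ZZ(k)$, with $k$ algebraically closed of characteristic $p$, and let $\widehat\O_z$ be the complete local ring of $\Sc^\Sigma_{W(k)}$ at $z$. Then there is a finite surjection $S\to\Spec\widehat\O_z$, with $S$ integral and local, which lifts to $\K'$.
\end{prp}
\begin{proof}
Choose a complex curve through a point of $\ZZ$ whose geometric generic K3 surface has Picard number one. After a finite cover, semistable reduction and the minimal model program give a projective $\Q$-factorial terminal model. Its canonical bundle is trivial, and its special fibre is reduced and dlt. Such a threefold is factorial \cite[Lemma 5.1]{Ka}. Hence the special fibre has simple normal crossings, except for rational double points off the double locus; compare \cite[\S4]{Mau}. An ample bundle on it has the form $L^b(\sum a_iV_i)$.

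Resolve the double points simultaneously after a further base change. By Kulikov's classification we obtain a polarized Kulikov family, and so a point of $\K'$ over $\ZZ$. Form $B\subset B^+$ from its special fibre. Lemma \ref{onto} gives a component $C$ mapping onto $\ZZ$. Choose $c\in C(k)$ over $z$, and put $e=\dim B$.

Let $Q$ be the complete local ring of $B^+_{W(k)}$ at the image of $c$. It is Cohen-Macaulay of dimension $e+1$. By Lemma \ref{def} the formal log family over $Q$ extends to $Q[[t]]$. Since $h^1(\O)=0$ and $h^2(\O)=1$, the locus to which $L$ extends is defined by one equation $f$, as in \cite{De}. By Proposition \ref{spread}(2), the ring $Q[[t]]/(f,t)$ is the complete local ring of $B$. So $Q[[t]]/(f)$ has pure dimension $e+1$, and $t$ is a non-zero-divisor in it. As $\K$ is algebraic, the formal family gives a morphism $\Spec Q[[t]]/(f)\to\K$.

Pull back $\K'$ along this morphism. Take an irreducible component $S_1$ through a point of characteristic zero of $C$ specializing to $c$. Since $\K'_\Q\to\K_\Q$ is flat, $S_1$ has dimension $e+1$. Every component of $\{t=0\}\subset S_1$ has dimension $e$ and is finite over the completion of $B$. As $B$ is flat, such a component meets characteristic zero. So it lies over a component of $B\times_\K\K'$ to which Lemma \ref{onto} applies.

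The closed fibre of $S_1\to\Spec\widehat\O_z$ lies in $\{t=0\}$, and therefore has dimension at most $e-19$. Cut $S_1$ by $e-19$ functions which make this fibre finite, and let $S$ be a component of the result. It is finite over $\widehat\O_z$, of dimension at least $20$. Since $\widehat\O_z$ is a domain of dimension $20$, the map is surjective.
\end{proof}

Every boundary point is the image of a point on a ray stratum of a refinement. So Theorem \ref{ext} and Proposition \ref{local} prove Theorem B.

\subsection{The interior}
From now on $p$ is odd. We use the following theorem of Rudakov, Zink and Shafarevich \cite{RZS} for $p\ge5$, and of Bragg and Lieblich \cite{BL} for $p=3$.
\begin{itemize}
\item[(N)] A K3 surface over $\overline\F_p((u))$ with geometric Picard number $22$ has potentially good reduction.
\end{itemize}
By the Tate conjecture \cite{MP1,KM,IIK} it applies to all supersingular K3 surfaces.

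Let $M$ be the coarse space of K3 surfaces with rational double points and an ample class of degree $2d$, not necessarily primitive. It is separated and of finite type. By the Torelli theorem, $\mathcal F'\to M$ descends to $Sh\to M$. A point of $M(K)$ extends over the trait exactly when its K3 surface has potentially good reduction. One direction is simultaneous resolution \cite{Ar}. The other uses the flops of \cite[\S4]{LM}; see \cite[\S2]{CLL} for equal characteristic.

\begin{prp}\label{int}
The morphism $Sh\to M$ extends to a finite morphism $\Sc\to M$.
\end{prp}
\begin{proof}
We extend scalars to $W(k)$ with $k=\overline\F_p$. Choose a compactification $\overline M$ of $M$. Let $\overline\Gamma\subset\Sc\times\overline M$ be the graph, let $\Gamma$ be its part over $M$, and let $\Theta\subset\Sc_k$ be the closed image of $\overline\Gamma\setminus\Gamma$.

\step1 The set $\Theta$ is proper. Otherwise a trait with generic point in $\Theta$ has its centre $z$ on a ray stratum, for a suitable $\Sigma$. Let $U\subset\Spec\widehat\O_z$ be the complement of the boundary. Proposition \ref{local} gives a finite morphism $S[1/t]\to\overline\Gamma\times_\Sc U$. It is surjective in characteristic zero, and hence surjective by flatness. Its image lies in $\Gamma$, so $U$ does not meet $\Theta$. This is a contradiction.

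\step2 The set $\Theta$ is stable under the Hecke correspondences at a prime $\ell\nmid2dnp$. These are finite \'etale, and each point of $\overline\Gamma(k)$ lifts to a K3 surface of Picard number one. Any two self-dual lattices in $\Lambda_d\otimes\Q_\ell$ are joined by a chain of neighbours. So it suffices to prove the following. Let $X$ have Picard number one and a smooth proper model $\X$. Embed $\overline K$ in $\C$, and let $X'$ have the Hodge structure
\[
\{x\in H^2(X,\Z):x\cdot\beta\in\ell\Z\}+\Z\beta/\ell,\qquad\beta\in L^\perp\setminus\ell L^\perp,\quad\beta^2\in2\ell^2\Z.
\]
Then $X'$ has potentially good reduction.

The class $\beta$ defines a $\mu_\ell$-gerbe on $\X$. Consider the algebraic space of simple torsion-free twisted sheaves $\mathcal E$ of rank $\ell$, with trivial determinant and $\chi(\mathcal E,\mathcal E)=0$. It is smooth over $\O_K$, since the trace identifies the obstructions with those of the determinant. The Mukai vector is $v=(\ell,\beta,\beta^2/2\ell)$, which is primitive. On $X_{\overline K}$ the Brauer class has order $\ell$, so all these sheaves are stable. By \cite{Yo}, the generic fibre is a K3 surface with Hodge structure $v^\perp/v$. The map $(r,x,s)\mapsto x-r\beta/\ell$ identifies this with the lattice above. So the generic fibre is $X'$.

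On $X_0$ choose a $v$-generic polarization $h$. The $h$-stable sheaves form an open and proper subspace $X'_0$ of the special fibre \cite{Li}. It is non-empty: lift $(X_0,h)$ to characteristic zero \cite{De}, apply \cite{Yo}, and specialize. The open subspace $X'\cup X'_0$ is separated, because a non-zero map between stable sheaves with the same Mukai vector is an isomorphism. A flat compactification of it has connected special fibre, in which $X'_0$ is open and closed. So it is already proper.

\step3 The set $\Theta$ contains no supersingular point. We work in one connected component of $\Sc^*$, and first show that $N_{12}$ is connected there. Choose two ample divisors whose intersection misses the boundary in the special fibre. By Lemma \ref{hasse}, every component of $N_{12}$ has dimension at least $8$, so it meets this intersection. By the same lemma, the part of $N_{12}$ in the intersection is cut out set-theoretically by $p$ and $13$ sections of powers of the ample bundle. The cone over our component is normal of dimension $21$. Grothendieck's connectedness theorem \cite[XIII.2.1]{SGA2}, applied at its vertex, shows that this part is connected. So $N_{12}$ is connected, and so is its preimage in $\overline\Gamma$.

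The set $\Gamma$ meets this preimage in an open subset. The subset is also closed: by Lemma \ref{crys} it is the part lying over the supersingular locus of $M$, and that locus is proper by (N). Finally it is non-empty. The supersingular K3 surface of Artin invariant one has a hyperbolic plane in its Picard lattice, and hence a primitive nef class of degree $2d$. The pair lifts to characteristic zero \cite{De}, and every geometric component of $Sh$ contains a point over the lift. So the whole preimage lies in $\Gamma$.

\step4 The set $\Theta$ is empty. Otherwise take $h\le11$ maximal with $\Theta\cap N_h\ne\emptyset$. This set is finite by Step 1 and Lemma \ref{hasse}, and it is Hecke stable. Choose a finite field over which its points, and all homomorphisms between their abelian varieties, are defined. The Frobenius of one of the points then lies in every conjugate of the level subgroup of ${\rm CSpin}(\Lambda_d)(\Q_\ell)$. A compact normal subgroup is central, so the Frobenius is a scalar. Thus the point is supersingular, a contradiction.

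\step5 Now $\Gamma$ is proper over $\Sc$. By Lemmas \ref{crys} and \ref{hasse} it is finite over $M$. Suppose that a fibre of $\Gamma\to\Sc$ contains a curve. Its image is a complete curve in $M$ along which the crystal is constant. Divide the polarization by an integer so that it becomes generically primitive, say of degree $2d_0$. By \cite{De} the curve lifts to a complete curve in the graph $\Gamma$ for $d_0$. By Lemma \ref{hasse} the period map for $d_0$ contracts it. But that map is \'etale on the primitive locus, outside finitely many points if $p=2$ \cite{MP1,IIK}. So no such curve exists, and $\Gamma\cong\Sc$.
\end{proof}

\subsection{Extension to stable pairs}

\begin{thm}
The stack $\mathcal P$ is proper, and the identity of $Sh$ extends uniquely to a morphism $\overline F\to\Sc^*$.
\end{thm}
\begin{proof}
Consider a smooth pair in characteristic zero over the generic point of a trait, and choose a period point for it. We claim that the surface is the generic fibre of a polarized Kulikov family. In residue characteristic zero one has instead Kulikov's theorem, to whose models the proof of Proposition \ref{limit} applies equally. In residue characteristic $p$, use Proposition \ref{int} if the period point specializes into $\Sc$. Otherwise it specializes to a ray stratum for a suitable $\Sigma$, and the trait lifts to the scheme $S$ of Proposition \ref{local}. This proves the claim.

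By Proposition \ref{limit} the pair has a stable limit, and these limits form a bounded family. Every point of $\mathcal P$ is such a limit. So $\mathcal P$ is of finite type, and proper by the valuative criterion.

Let $F$ be the fibre of the graph of $\overline F\dashrightarrow\Sc^*$ over a geometric point $(X,R)$. By Proposition \ref{limit}, all traits with this limit have the same type. In type I the pair determines a point of $M$, since $\Pic X$ is torsion-free. Then $F$ lies in a fibre of the finite map $\Sc\to M$. In types II and III, Theorem \ref{ext} and (b) show that $F$ lies in an affine scheme. In all cases $F$ is finite.
\end{proof}

This proves parts (1) and (2) of Theorem A.

\begin{rem}\label{two}
The assumption $p\ne2$ is used only through (N), here and in the next section. So Theorem A holds for $p=2$ provided that (N) does. We do not prove (N) in that case.
\end{rem}

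\section{Applications}

\subsection{The compactification is semitoroidal}
Choose $\Sigma$ so fine that $\rho$ is regular on $\Sc^\Sigma_\Q$. We show that no further modification of the boundary is needed at $p$.

\begin{thm}
The rational map $\rho\colon\Sc^\Sigma\dashrightarrow P$ is regular outside a closed set $\Xi$ of supersingular points. If $p>2d+3$, it is regular everywhere.
\end{thm}
\begin{proof}
Let $z$ be a point with values in an uncountable algebraically closed field $k$ of characteristic $p$. Consider the traits centred at $z$, with residue field $k$, on whose generic fibre $L$ is ample and $R^{\rm rc}$ is a sum of rational curves. Their stable limits are the $k$-points of the fibre of the graph. So it suffices to show that these limits form a countable set.

\step1 Let $z\in\Sc$. By Proposition \ref{int} all the traits give the same K3 surface $X_0$. The limit divisor is a sum of rational curves $C$ contained in members of $|L|$. There are countably many such curves unless one of them moves. In that case $X_0$ is uniruled, hence supersingular. Moreover $C$ is then nef, so $C^2\le C\cdot L\le2d$ and $p_a(C)\le d+1$. By \cite{IIL}, a surface dominated by a family of rational curves, one of which has all $\delta$-invariants less than $(p-1)/2$, has negative Kodaira dimension. So a curve can move only if $p\le2d+3$.

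\step2 Let $z$ lie on a ray stratum of any refinement of $\Sigma$. All the traits lift to the scheme $S$ of Proposition \ref{local}, so they give the same log surface $X_0$. Choose the uniformizer $\varpi$ so that $t/\varpi^e$ has residue $1$, where $e$ is the valuation of $t$. Then the surface $X_0'$ in Step 1 of Proposition \ref{limit} depends only on $e$ and on the subdivision. Hence there are countably many $X_0'$.

Each rational curve in $R^{\rm rc}$ specializes to a stable map of genus zero to $X_0'$, whose image contains no stratum. This map is balanced. Indeed, near the image of $\gamma$ the model is $xy=\varpi$, and $x$ has no zero or pole on the nearby generic fibre. So the valuation of $x$ is harmonic along $\gamma$, and its slopes on the edges leaving $\gamma$ are the contact orders, with opposite signs on the two sides. By Lemma \ref{rigid} there are countably many divisors $R_0$. By Remark \ref{depends} there are countably many stable limits. Thus $\rho$ is regular along every ray stratum.

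\step3 Let $z$ lie on the stratum $\ZZ_\sigma$ of an arbitrary cone $\sigma$. A trait centred at $z$ has its centre on the stratum $\ZZ_\lambda$ of a refinement, where $\lambda$ is a ray in the interior of $\sigma$. The projection $\ZZ_\lambda\to\ZZ_\sigma$ is a torsor under a torus. By the choice of $\Sigma$, the morphism $\ZZ_\lambda\to P$ of Step 2 factors through $\ZZ_\sigma$ in characteristic zero. The strata are flat and $P$ is separated, so it descends to a morphism $\ZZ_\sigma\to P$ over $\Z_{(p)}$. For the same reason this morphism does not depend on $\lambda$. Hence all traits centred at $z$ have the same stable limit.
\end{proof}

By normality $\rho$ lifts to $\Sc^\Sigma\setminus\Xi\to\overline F$. Over $\Sc\setminus\Xi$ this is a section of the separated birational morphism $\overline F\to\Sc^*$, which is therefore an isomorphism there. This completes the proof of Theorem A.

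\subsection{Supersingular points}

\begin{exa}\label{three}
Let $p=3$ and let $d$ be arbitrary. Take $\pi\in\O_K$ with $0<v(\pi)<v(3)$, and general polynomials $a$, $b$ over $\O_K$ of degrees $8$ and $12$. Consider the elliptic K3 surface
\[
y^2=x^3+\pi a(s)x+b(s),
\]
with $L$ the sum of the zero section and $d+1$ fibres. Its reduction is the quasi-elliptic K3 surface $y^2=x^3+b(s)$, with rational double points, which does not depend on $a$. So, for fixed $b$, the period points specialize into one finite fibre of $\Sc\to M$.

Every member of $|L|$ consists of the section and fibres. Hence the divisor given by $\rho$ in characteristic zero is supported on the section and on singular fibres, and it contains at least one fibre. The roots of the discriminant $4\pi^3a^3+27b^2$ reduce to the roots of $a$. Varying $a$, we get infinitely many stable limits. Therefore $\Xi\ne\emptyset$, and $\overline F\to\Sc^*$ contracts a curve to a supersingular point.
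\end{exa}

\end{document}
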